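\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mf}{\mathfrak}
\newcommand{\F}{\mathcal{F}}
\newcommand{\kk}{\mathcal{K}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Injectivity radius in higher rank]{Logarithmic Growth of the Injectivity Radius in Higher Rank}
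\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the symmetric space of a simple Lie group $G$ of real rank at least two. We show that in any quotient $\La\bs X$ of infinite volume, the ball of radius $R$ about a given point contains, for large $R$, a point of injectivity radius at least $c\log R$. Here $c>0$ depends only on $G$. We also show that for an arbitrary lattice of large covolume $V$, the points of injectivity radius at most $c\log\log V$ fill a proportion at most $(\log V)^{-c}$ of the quotient. The proofs rest on a finite scale form of the correspondence between harmonic measures and measures invariant under a minimal parabolic subgroup.
\end{abstract}
\maketitle

\section*{Introduction}

This article concerns the size of embedded balls in locally symmetric spaces of higher rank. Throughout, $G$ is a connected simple Lie group with trivial center and real rank at least two, $X=G/K$ is its symmetric space, and $\La<G$ is a discrete subgroup. It need not be torsion free, finitely generated or Zariski dense. The injectivity radius $\inj(x)$ of $x\in\La\bs X$ is half the least displacement of a lift of $x$ by a nontrivial element of $\La$. The letters $c$ and $C$ denote positive constants which depend only on $G$ and may change from line to line.

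Two theorems assert that $\La\bs X$ contains large embedded balls. Fr\k{a}czyk and Gelander \cite{FG} proved the conjecture of Margulis that $\inj$ is unbounded when the volume is infinite. Ab\'ert, Bergeron, Biringer, Gelander, Nikolov, Raimbault and Samet \cite{7s} proved that for lattices of covolume tending to infinity, the set where $\inj\le r$ has relative volume tending to zero for each fixed $r$. Both proofs pass to a limit measure on the space of subgroups and identify it with the theorems of Nevo--Zimmer \cite{NZ} or Stuck--Zimmer \cite{SZ}. They leave open how far one must travel, or how large the covolume must be, before a ball of given radius appears. Our main result gives a bound of the first kind.

\begin{main}\label{thm:main}
There are $c,C>0$ with the following property. Let $x\in\La\bs X$ satisfy $\inj(x)\ge\eps$, where $0<\eps<1$, and let $R\ge C(1+\log(1/\eps))$. If the volume of $\La\bs X$ is infinite, or merely at least $e^R$, then the ball of radius $R$ about $x$ contains a point of injectivity radius at least $c\log R$.
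\end{main}

In particular, if the largest injectivity radius in $B(x,R)$ is $o(\log R)$ along some sequence of radii, then $\La$ is a lattice. The same method gives a bound of the second kind.

\begin{main}\label{thm:lattice}
There are $c,C>0$ such that every lattice $\La<G$ with $V=\vol(\La\bs X)\ge C$ satisfies
$$\vol\{x\in \La\bs X:\ \inj(x)\le c\log\log V\}\le \frac{V}{(\log V)^{c}}.$$
\end{main}

\begin{remark}
Under arithmetic hypotheses there are earlier rates for lattices: a power saving for congruence subgroups of a fixed cocompact lattice \cite{7s}, and a bound in terms of the degree of the trace field \cite{FHR}. Theorem \ref{thm:lattice} needs no congruence assumption, and its proof uses no arithmetic. It has the same shape as the bound of Ab\'ert, Glasner and Vir\'ag for Ramanujan graphs \cite{AGV}. In infinite volume, the only earlier rate we know of is a fourfold iterated logarithm of $R$. We recall it from a recent announcement by Gekhtman, Machado, Solan and Yifrach, but have not been able to check this reference. We do not know whether our rates are optimal.
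\end{remark}

The starting point is the correspondence between harmonic measures and measures on the frame bundle invariant under a minimal parabolic subgroup $B$. It goes back to Furstenberg \cite{Fu} and was established for laminations by Connell and Mart\'inez \cite{CM}. They obtain the $B$-invariant measure by lifting the heat kernel along the radial field of Weyl chambers, using the fact that its radial part becomes almost translation invariant. We use this mechanism without passing to the limit. A radial average of radius about $S$, spread evenly in the Weyl chamber, lifts to a measure that is $B$-invariant up to an error of order $1/S$. It therefore turns bounded functions on $\La\bs X$ into almost $\La$-invariant functions on $G/B$.

We follow such a function along a random path in a singular direction. This is a quantitative form of the density point argument in the factor theorems of Margulis \cite{Ma} and Nevo--Zimmer \cite{NZ}, arranged so that every loss is polynomial. Wherever the path meets a short loop in general position, the function must be nearly constant. If short loops are everywhere, this contradicts property (T), by the entropy argument of Kaimanovich and Vershik \cite{KV}. As in \cite{FG}, the very thin part is controlled by an inequality of Gelander, Levit and Margulis \cite{GLM}.

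Section \ref{sec:prelims} contains the Lie theory we need. Section \ref{sec:frames} treats the frame bundle and the almost invariant measures. In Section \ref{sec:proof} we state the key estimate and deduce Theorem \ref{thm:main}. The estimate is proved in Section \ref{sec:lift}. Section \ref{sec:apps} gives two applications and the proof of Theorem \ref{thm:lattice}.

\section{The group $G$ and its singular directions}\label{sec:prelims}

We identify $G$ with its adjoint image, a closed semialgebraic subset of $\operatorname{End}(\mf g)$, and write $gZ$ for $\operatorname{Ad}(g)Z$. Fix a Cartan decomposition $\mf g=\mf k+\mf p$. Its inner product defines the metric on $X$, the operator norm $\norm{\cdot}$, and the distance $\dist$ in $\operatorname{End}(\mf g)$. Put $o=eK$, $|g|=d(o,go)$ and $D_R=\{g:|g|\le R\}$. Then $c|g|\le\log\norm g\le C|g|$.

Let $\mf a\subset\mf p$ be maximal abelian, $\Pi$ a set of simple restricted roots, and $B=MAN$ the associated minimal parabolic subgroup. We write $H_\beta\in\mf a$ for the vector dual to $\beta\in\mf a^*$, and $\rho$ for the half sum of the positive roots with multiplicity. Let $\F=G/B$, let $\nu$ be its $K$-invariant probability measure, and put $\nu_{go}=g_*\nu$. The \emph{Poisson transform} of a bounded Borel function $\phi$ on $\F$ is the harmonic function $u(x)=\int\phi\,d\nu_x$. Differentiating the Poisson kernel gives
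\begin{equation}\label{eq:grad}
\nabla u(o)=2\int_K\phi(kB)\,kH_\rho\,dk .
\end{equation}

We use two standard facts.
\begin{itemize}
\item[(L)] (\L ojasiewicz inequality, \cite[\S2.6]{BCR}.) Let $F_1,F_2$ be continuous semialgebraic functions on a closed semialgebraic set $E$, with $F_2=0$ wherever $F_1=0$. Then $|F_2(z)|^d\le C(1+\norm z)^C|F_1(z)|$ for some $d$ and $C$. If $E$ is compact, every continuous semialgebraic function on $\{F_1\ne0\}$ is $O(|F_1|^{-C})$ for some $C$.
\item[(R)] (Remez type inequality, cf.\ \cite[\S3]{KM}.) If $F$ is a polynomial of bounded degree which does not vanish identically on $K$, then $\{k:|F(k)|\le\eta\max_K|F|\}$ has Haar measure at most $C\eta^c$.
\end{itemize}

\subsection{The subgroups attached to a simple root}
Fix $\alpha\in\Pi$. The subalgebra $\mf g^\alpha$ generated by $\mf g_{\pm\alpha}$ is simple of real rank one. Let $K_\alpha$ be the centralizer of $\ker\alpha$ in $K$. The set $\F_\alpha=K_\alpha B/B\subset\F$ is the flag variety of $\mf g^\alpha$, and we give it the $K_\alpha$-invariant probability measure.

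Let $\mf u$ be the sum of the $\mf g_\beta$ with $\beta<0$ and $\beta\notin\R\alpha$. Put $U=\exp\mf u$ and $U_R=\exp\{Z\in\mf u:\norm Z\le R\}$. Let $s\in A$ be the element whose logarithm is annihilated by $\alpha$ and has value $1$ on the other simple roots. Then $s$ fixes $\F_\alpha$ pointwise and contracts $\mf u$ by a factor of at least $e$. The map $(v,\zeta)\mapsto v\zeta$ is a diffeomorphism from $U\times\F_\alpha$ onto a conull open subset of $\F$.

Let $\Theta\subset\Pi$ consist of $\alpha$ and the simple roots orthogonal to it. Since $G$ is simple of rank at least two, $\Theta\neq\Pi$. Let $Q=Q_\alpha$ be the parabolic subgroup of type $\Theta$ containing all \emph{negative} root groups, with Levi decomposition $\mf q=\mf l_\Theta+\mf u_\Theta$. The algebra $\mf g^\alpha$ is an ideal of $\mf l_\Theta$. Let $\mf h$ be the sum of $\mf u_\Theta$ and the centralizer of $\mf g^\alpha$ in $\mf l_\Theta$, and let $H$ be the corresponding connected group. Then $Q$ normalizes $\mf h$, and
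$$\mf q=\mf g^\alpha\oplus\mf h,\qquad \ker\alpha+\mf u\subset\mf h .$$

The group $Q$ acts on $\mf q/\mf h\cong\mf g^\alpha$, hence on $\F_\alpha$, and $Q\cap B$ fixes the base point. This gives a $Q$-equivariant map $\pi:QB/B\to\F_\alpha$, defined almost everywhere on $\F$. It is $H$-invariant, and $\pi(v\zeta)=\zeta$.

For $\psi:\F_\alpha\to[0,1]$, let $u_\psi$ be the Poisson transform of $\psi\circ\pi$. It is $H$-invariant. Since $\pi_*\nu$ is $K_\alpha$-invariant, the restriction of $u_\psi$ to the symmetric space of $\mf g^\alpha$ is the rank one Poisson transform of $\psi$. Applying \eqref{eq:grad} in rank one, we get
\begin{equation}\label{eq:ell}
|\ell(\psi)|\le C|\nabla u_\psi(o)|,\qquad\text{where}\quad \ell(\psi)=\int_{K_\alpha}\psi(kB)\,kH_\alpha\,dk .
\end{equation}

\begin{lemma}\label{lem:generate}
If $\ga\in G\setminus Q$, the subalgebra $\mf s$ generated by $\mf h$ and $\ga\mf h$ contains a conjugate of $\mf a+\mf n$. In particular $\mf s+\mf k=\mf g$.
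\end{lemma}

\begin{proof}
Since $Q$ normalizes $\mf h$, the Bruhat decomposition lets us assume that $\ga=w\in N_K(A)\setminus Q$.

Suppose $w\alpha\ne\pm\alpha$. Then $\mf s\supset\ker\alpha+w\ker\alpha=\mf a$. One of the roots $\pm w^{-1}\alpha$ occurs in $\mf u$, so $\mf s$ contains $\mf g_{-\alpha}+\mf g_{-2\alpha}$ or $\mf g_{\alpha}+\mf g_{2\alpha}$. Together with $\mf u$, either one gives a Weyl conjugate of $\mf n$.

Suppose $w\alpha=\pm\alpha$. Then $\mf g^\alpha$ normalizes $\mf h$ and $w\mf h$, so $\mf s+\mf g^\alpha$ is a subalgebra containing $\mf q$ and $w\mf q\neq\mf q$. It is therefore a strictly larger parabolic subalgebra, and contains $\mf g_\beta$ for some $\beta\in\Pi\setminus\Theta$. As $\mf a$ normalizes $\mf s$, we have $\mf g_\beta\subset\mf s$. Choose $X_\pm\in\mf g_{\pm\beta}$ with $[X_+,X_-]=H_\beta$, and let $Z\in\mf g_{-\alpha}$. Then $[X_+,Z]=0$ and $[X_-,Z]\in\mf u$, so
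$$-\alpha(H_\beta)Z=[X_+,[X_-,Z]]\in\mf s .$$
Since $\alpha(H_\beta)\ne0$, the ideal $\mf s\cap\mf g^\alpha$ of $\mf g^\alpha$ is nonzero. Hence $\mf s\supset\mf q$.
\end{proof}

\begin{lemma}\label{lem:flat}
There is $C_1$ such that if $r\ge1$, $|\ga|\le r$ and $\dist(\ga,Q)\ge e^{-r}$, then for every $\psi$,
$$|\nabla u_\psi(o)|\le e^{C_1r}\sup_{d(o,x)\le1}|u_\psi(\ga x)-u_\psi(x)|.$$
\end{lemma}

\begin{proof}
Call the supremum $\eta$. The function $f=u_\psi\circ\ga-u_\psi$ is harmonic, so its derivatives at $o$ of order at most $\dim\mf g$ are $O(\eta)$. View elements of $\mf g$ as Killing fields. Then $Zu_\psi=0$ for $Z\in\mf h$, and $Zu_\psi=-Zf$ for $Z\in\ga^{-1}\mf h$.

Fix a basis $(Z_i)$ of $\mf h$, and form all iterated brackets of length at most $\dim\mf g$ in the $Z_i$ and $\ga^{-1}Z_i$. Each such bracket $Z$ has norm at most $e^{Cr}$. Expanding it into words shows that $|Zu_\psi(o)|\le e^{Cr}\eta$. Consider the projections of these brackets to $\mf p$, and the sum of the squares of the maximal minors of the resulting matrix. This is a polynomial in $\ga$, which by Lemma \ref{lem:generate} has no zero outside $Q$. By (L) it is at least $e^{-Cr}$. Cramer's rule finishes the proof.
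\end{proof}

Next we give a criterion for a Poisson transform to be close to some $u_\psi$. Given a Borel function $\phi:\F\to[0,1]$ and a probability measure $m$ on $U$, define $\Psi(g)\in L^2(\F_\alpha)$ for $g\in G$ by
\begin{equation}\label{eq:Psi}
\Psi(g)(\zeta)=\int_U\phi(gv\zeta)\,dm(v).
\end{equation}

\begin{lemma}\label{lem:compare}
Let $u$ be the Poisson transform of $\phi$, and let $m$ be supported in $U_\tau$ with $\tau\le1$. For $r,R\ge1$, $g\in G$, $\psi:\F_\alpha\to[0,1]$ and $d(o,x)\le r+1$,
$$|u(gx)-u_\psi(x)|\le e^{Cr}\Big(R^{-c}+R^C\tau+R^C\Big(\int_{U_R}\norm{\Psi(gv)-\psi}_2^2\,dv\Big)^{1/2}\Big).$$
\end{lemma}

\begin{proof}
Replacing $\phi$ by $\phi\circ g$, we may assume $g=e$. Let $e_0$ be a unit vector spanning $\bigwedge^{\dim\mf n}\mf n\subset\bigwedge^{\dim\mf n}\mf g$. By the usual formula for $\nu$ on the open Bruhat cell, the density of $\nu_x$ on $U\times\F_\alpha$ is, for $x=ho$,
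$$\kk_x(v,kB)=\text{const}\cdot\norm{h^{-1}vk\,e_0}^{-1}.$$
Thus $\kk_x$ and its first derivatives in $v$ are at most $e^{Cr}(1+\norm{\log v})^C$.

The open cell is the set of $kB$ at which the polynomial $F(k)=\langle ke_0,e_0\rangle$ is nonzero. By (L), the $U$-coordinate of $kB$ satisfies $\norm{\log v}\le C|F(k)|^{-C}$. Since $\nu_x\le e^{Cr}\nu$, (R) shows that the complement of $U_R\F_\alpha$ has $\nu_x$-measure at most $e^{Cr}R^{-c}$.

These bounds show that for $v'\in U_\tau$ the probability densities $\kk_x(v,\zeta)$ and $\kk_x(vv'^{-1},\zeta)$ differ in $L^1$ by at most $e^{Cr}(R^{-c}+R^C\tau)$. Up to that error, then, $u(x)$ equals $\iint\Psi(v)(\zeta)\kk_x(v,\zeta)\,dv\,d\zeta$. Also $u_\psi(x)=\iint\psi(\zeta)\kk_x(v,\zeta)\,dv\,d\zeta$. Subtract these, and use the tail bound outside $U_R$ and the Cauchy--Schwarz inequality inside it.
\end{proof}

\section{The frame bundle of a locally symmetric space}\label{sec:frames}

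Let $Y=\La\bs G$, with its right $G$-action and its Haar measure. We call its points \emph{frames}. The stabilizer of $y=\La g$ is $\La_y=g^{-1}\La g$. Put
$$\iota(y)=\inf_{\ga\in\La_y\setminus\{e\}}|\ga|,\qquad \varrho(y)=\min\Big(1,\inf_{\ga\in\La_y\setminus\{e\}}\norm{\ga-1}\Big).$$
Both functions are $K$-invariant, and $\iota=2\inj$. We have $\iota(yg)\le\iota(y)+2|g|$, $\varrho(yg)\ge e^{-C|g|}\varrho(y)$ and $\varrho\ge c\min(1,\iota)$. Packing small balls in $G$ gives
\begin{equation}\label{eq:count}
\#(\La_y\cap D_R)\le Ce^{CR}\varrho(y)^{-\dim G}.
\end{equation}

Bi-$K$-invariant measures on $G$ commute under convolution, and we use this repeatedly. The norm of a measure is its total variation. Let $b$ be the normalized Haar measure on $D_1$. Since $G$ has property (T), there is $\kappa\in(0,1)$ such that $b$ acts with norm at most $1-\kappa$ in every unitary representation without invariant vectors \cite{BHV}.

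The key inequality of \cite{GLM} is the following. There are $\delta>0$, $\theta<1$ and a compactly supported bi-$K$-invariant probability measure $\mu_0$ such that, for all $\La$ and $y$,
$$\int\varrho_0(yh)^{-\delta}\,d\mu_0(h)\le\theta\varrho_0(y)^{-\delta}+C.$$
Here $\varrho_0$ is the discreteness radius measured in exponential coordinates, which is within a bounded factor of $\varrho$. Let $\mu$ be the convolution of $b$ with a sufficiently high fixed power of $\mu_0$. Then $W=\varrho^{-\delta}$ satisfies
\begin{equation}\label{eq:GLM}
\int W\,d(\delta_y*\mu^t)\le2^{-t}W(y)+C\qquad(t\ge0).
\end{equation}
Fix $R_0\ge1$ such that $\mu$ is supported in $D_{R_0}$.

\subsection{Transverse frames}
We say that $y$ is \emph{$(\alpha,r)$-transverse} if some $\ga\in\La_y$ satisfies $|\ga|\le r$ and $\dist(\ga,Q_\alpha)\ge e^{-r}$. The condition becomes weaker as $r$ grows. Short loops produce transverse frames in two ways.

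\begin{lemma}\label{lem:transverse}
There is $C_0\ge1$ such that the following hold whenever $\alpha\in\Pi$, $r\ge1$ and $\varrho(y)\ge e^{-r}$.
\begin{enumerate}
\item If $\iota(y)\le r$, then $yk$ is $(\alpha,C_0r)$-transverse for all $k\in K$ outside a set of measure $e^{-r}$.
\item If $\iota\le r$ on all of $yD_{C_0r}$, then $y$ is $(\alpha,C_0r)$-transverse.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $\ga\in\La_y\setminus\{e\}$ with $|\ga|\le r$. Let $F_\ga(k)$ be the squared Hilbert--Schmidt norm of the map $\mf q\to\mf g/\mf q$ induced by $k^{-1}\ga k$. It is a polynomial in $k$ of bounded degree, and $F_\ga(k)\le C\dist(k^{-1}\ga k,Q)^2$. Since $G=KQ$ is simple and $Q\ne G$, we have $\bigcap_kkQk^{-1}=\{e\}$. So the function $\ga\mapsto\max_KF_\ga$ vanishes only at $e$. Now (L) gives $\max_KF_\ga\ge e^{-Cr}$, and (R) gives the claim.

(2) Let $Z_0\in\mf a$ be annihilated by $\Theta$ and have value $1$ on the other simple roots. Put $a=\exp(nZ_0)$, where $n\ge r$ will be a fixed multiple of $r$. We have $QZ_0=Z_0+\mf u_\Theta$, and $v\mapsto vZ_0$ is a diffeomorphism from $\exp\mf u_\Theta$ onto this affine space. Moreover $a$ contracts $\mf u_\Theta$ by a factor of at least $e^{n}$. Elements $q\in Q$ are block triangular for the eigenspaces of $a$, and $\norm{aqa^{-1}}\le C\norm q$.

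Suppose $y$ is not $(\alpha,C_0r)$-transverse, where $C_0r$ is a large multiple of $n$. Let $Z$ be in the unit ball of $\mf u_\Theta$, and write $Z_0+Z=vZ_0$ with $v\in\exp\mf u_\Theta$. By hypothesis there is $\ga'\in\La_{yva}\setminus\{e\}$ with $|\ga'|\le r$. The element $\ga=va\ga'a^{-1}v^{-1}\in\La_y$ has $|\ga|\le Cn$, so $\dist(\ga,Q)<e^{-C_0r}$. As $va\in Q$, the element $\ga'$ is within $e^{Cn-C_0r}$ of some $q\in Q$, and $\norm q\le e^{Cr}$. Conjugating back and using the facts above, we find
\begin{equation}\label{eq:slab}
\norm\ga\le e^{Cr},\qquad \norm{(\ga-1)(Z_0+Z)}\le e^{Cr-n},
\end{equation}
with $C$ independent of $n$.

By \eqref{eq:count}, at most $e^{Cr}$ elements $\ga\in\La_y\setminus\{e\}$ satisfy the first inequality. An element of $G$ that fixes $Z_0+\mf u_\Theta$ pointwise preserves the opposite nilradical, and fixes it pointwise by duality. The two nilradicals generate $\mf g$, so such an element is trivial. By (L), each of the affine maps $Z\mapsto(\ga-1)(Z_0+Z)$ therefore has supremum norm at least $e^{-Cr}$ on the unit ball. Hence the second inequality in \eqref{eq:slab} confines $Z$ to a slab of width $e^{Cr-n}$. If $n$ is a large enough multiple of $r$, these $e^{Cr}$ slabs cannot cover the unit ball. This is a contradiction.
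\end{proof}

\subsection{Almost invariant measures}
The following measures play the role of the heat kernel and its radial lift in \cite{CM}. Let $S\ge1$. Choose $Z$ uniformly in the cube $\{Z\in\mf a:S\le\beta(Z)\le2S\text{ for all }\beta\in\Pi\}$, and choose $n$ uniformly in the exponential of the unit ball of $\mf n$. Let $\omega_S$ be the law of $\exp(Z)\,n\,o\in X$. Let $\sigma_S$ be the bi-$K$-invariant probability measure on $G$ with image $\int_Kk_*\omega_S\,dk$ in $X$. It is absolutely continuous and supported in $D_{CS}$.

\begin{lemma}\label{lem:folner}
Let $f:\La\bs X\to[0,1]$ be Borel and let $y\in Y$. There is a Borel function $\phi:\F\to[0,1]$, with Poisson transform $u$, such that for all $\lambda\in\La_y$ and $h\in G$,
$$\sup|\phi\circ\lambda-\phi|\le\frac{C(1+|\lambda|)}S,\qquad\Big|u(ho)-\int f\,d(\delta_{yh}*\sigma_S)\Big|\le\frac{C(1+|h|)}S.$$
\end{lemma}

\begin{proof}
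We first check that
\begin{equation}\label{eq:folner}
\norm{q_*\omega_S-\omega_S}\le C(1+|q|)/S\qquad(q\in B).
\end{equation}
Write $q=m_0a_0n_0$, so that $|a_0|\le|q|$ and $|n_0|\le2|q|$. The group $M$ preserves $\omega_S$. The element $a_0$ translates the cube, at a cost of $C|q|/S$. Finally $n_0\exp(Z)n=\exp(Z)n_1n$ with $\norm{\log n_1}\le Ce^{C|q|-S}$. This costs at most $C/S$ when $|q|\le cS$, and otherwise \eqref{eq:folner} is trivial.

Define $\phi(kB)=\int f(ykx)\,d\omega_S(x)$ for $k\in K$. Given $h\in G$, write $hk=k'q$ with $k'\in K$ and $q\in B$. Then $|q|=|h|$, so by \eqref{eq:folner},
$$\Big|\phi(hkB)-\int f(yhkx)\,d\omega_S(x)\Big|\le C(1+|h|)/S.$$
Taking $h=\lambda$ gives the first assertion. Averaging over $k$ gives the second.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix $r\ge1$ and positive integers $n$ and $J$. For each $\alpha\in\Pi$ define a random path in $G$ by
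\begin{equation}\label{eq:path}
g_0=k_0,\qquad g_j=g_{j-1}\,s^n\,v_j,
\end{equation}
where $k_0\in K$ and $v_1,v_2,\ldots\in U_1$ are independent and uniform. Let $p_\alpha(y)$ be the probability that fewer than $e^{-r}J$ of the frames $yg_1,\dots,yg_J$ are $(\alpha,r)$-transverse. Put $p=\sum_\alpha p_\alpha$, which is a $K$-invariant function on $Y$. The key estimate says that where $p$ is small, the measure $\delta_y*\sigma_S$ hardly depends on $y$.

\begin{proposition}\label{prop:key}
For every $r\ge C$ one can choose $n,J,S$, independently of $\La$, such that $e^r\le J$ and $nJ\le S\le e^{Cr}$, and such that for all $y\in Y$ and all $Z\in\mf p$ with $\norm Z\le R_0$,
$$\norm{\delta_{y\exp Z}*\sigma_S-\delta_y*\sigma_S}\le C\Big(e^{-r}+\int_0^1p(y\exp\tau Z)\,d\tau\Big).$$
\end{proposition}

We assume this for now and prove the theorem. Let $y_0$ be a frame over $x$, so that $\varrho(y_0)\ge c\eps$. Put $r_1=c_1\log R$, and suppose for a contradiction that
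$$\iota\le r_1\quad\text{on } y_0D_R .$$
Apply the proposition with $r=C_0r_1$, taking $c_1$ so small that $S\le\sqrt R$. Write $\sigma=\sigma_S$, and put
$$T_0=\lceil A_1(S+\log(1/\eps))\rceil,\qquad T=A_2T_0,$$
where the integers $A_1,A_2$ will depend only on $G$. Let $(y_t)$ be the $\mu$-random walk on $Y$ started at $y_0$. All frames used below lie in $y_0D_{CT}$. If the constant in the theorem is large enough, then $r$ is large, $T\le R$ and $CT+r\le R$. So Lemma \ref{lem:transverse}(2) applies to each of these frames at which $\varrho\ge e^{-r_1}$.

\subsection{Nearby starting points give nearby measures}
Set
$$\mathcal D(y)=\int\norm{\delta_{yh}*\sigma-\delta_y*\sigma}\,d\mu(h).$$
We claim that
\begin{equation}\label{eq:forget}
\E\,\mathcal D(y_t)\le Ce^{-cr_1}\qquad(T_0\le t\le T).
\end{equation}
Let $\exp(Z)k$ have law $\mu$, let $\tau$ be uniform in $[0,1]$, and let $\mu'$ be the law of $\exp(\tau Z)k$. This is a bi-$K$-invariant measure. By the proposition, $\mathcal D(y)\le Ce^{-r}+C\int p(yh)\,d\mu'(h)$.

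By Lemma \ref{lem:transverse}(2), a frame in our range which is not $(\alpha,r)$-transverse has $W>e^{\delta r_1}$. In the event defining $p_\alpha$, this holds for at least half of the frames on the path. Markov's inequality gives
$$p_\alpha(y)\le 2e^{-\delta r_1}\cdot\frac1J\sum_{j=1}^J\E\,W(yg_j).$$
Now $W$ is $K$-invariant and $g_0$ is uniform in $K$. So if $h$ has law $\mu'$, then $\E\,W(y_thg_j)=\int W\,d(\delta_{y_0}*\mu^t*\mu'')$ for a bi-$K$-invariant probability measure $\mu''$ supported in $D_{CS}$. We commute $\mu''$ with $\mu^t$ and apply \eqref{eq:GLM}. This bounds the integral by $2^{-t}e^{CS}W(y_0)+C$. For a suitable $A_1$ the bound is at most $C$ when $t\ge T_0$, which proves \eqref{eq:forget}.

\subsection{Entropy}
The measure $\delta_y*b*\sigma*\mu^j$ has a bounded, compactly supported density $f$ on $Y$. Put $\Ent_j(y)=-\int f\log f$ and
$$I_j(y)=\Ent_{j+1}(y)-\int\Ent_j(yh)\,d\mu(h).$$
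Let $\sP_h=\delta_{yh}*b*\sigma*\mu^j$. The $\mu$-average of these measures is $\delta_y*b*\sigma*\mu^{j+1}$. Since relative entropy is nonnegative, every probability measure $\sP'$ satisfies
$$I_j(y)\le\iint\log\frac{d\sP_h}{d\sP'}\,d\sP_h\,d\mu(h).$$

Let $b'$ be the normalized Haar measure on $D_{R_0+1}$, and put $\sP_*=\delta_y*b'*\sigma*\mu^j$. Then $\sP_h\le C\sP_*$ for $h\in D_{R_0}$. Taking $\sP'=\sP_*$ gives $I_j(y)\le C$.

Next take $\sP'=(1-\eta)\sP_e+\eta\sP_*$ with $\eta=e^{-r_1}$. Then $z=d\sP_h/d\sP'\le C/\eta$, and so $z\log z\le(1+\log(C/\eta))(z-1)_+$. Commutativity gives $\norm{\sP_h-\sP_e}\le\norm{\delta_{yh}*\sigma-\delta_y*\sigma}$. Hence
$$I_j(y)\le Cr_1\big(\mathcal D(y)+e^{-r_1}\big).$$

We use the first bound for $t<T_0$, and the second with \eqref{eq:forget} for $t\ge T_0$. Since $\Ent_0\le\log\vol(D_{CS})\le CS$, telescoping gives
\begin{equation}\label{eq:upper}
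\Ent_T(y_0)=\E\Ent_0(y_T)+\sum_{t=0}^{T-1}\E\,I_{T-1-t}(y_t)\le CT_0+Cr_1e^{-cr_1}T.
\end{equation}

For a lower bound, let $f$ be the density of $\delta_{y_0}*b*\sigma*\mu^T$. By \eqref{eq:count}, the density of $\delta_{y_0}*b$ has squared $L^2$ norm at most $C\eps^{-\dim G}$. Each factor $\mu$ contains a factor $b$, so
$$\norm f_2^2\le\frac1{\vol Y}+C(1-\kappa)^{2T}\eps^{-\dim G}.$$
Here $\vol Y\ge e^R\ge e^T$. By Jensen's inequality,
$$\Ent_T(y_0)\ge-\log\norm f_2^2\ge\kappa T-CT_0.$$
Comparing with \eqref{eq:upper}, we get $\kappa\le C/A_2+Cr_1e^{-cr_1}$, with $C$ independent of $A_2$. This is false when $A_2$ and $R$ are large. So $\iota>c_1\log R$ somewhere on $y_0D_R$, which proves Theorem \ref{thm:main}. \qed

\section{Following a harmonic function in a singular direction}\label{sec:lift}

We now prove Proposition \ref{prop:key}. It will follow from Lemma \ref{lem:folner} and the next statement.

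\begin{proposition}\label{prop:gradient}
Let $r\ge C$ and $\eta=e^{-(C_1+2)r}$. One can choose $n$ and $J$, independently of $\La$, with $n\le Cr$ and $e^r\le J\le e^{Cr}$, so that the following holds. Let $L\le CnJ$ be an upper bound for $2|g_j|+r$ over all $j\le J$ and all paths \eqref{eq:path}. Suppose that $y\in Y$ and that $\phi:\F\to[0,1]$ is a Borel function with
\begin{equation}\label{eq:almost}
\sup|\phi\circ\lambda-\phi|\le\eta\qquad\text{for all }\lambda\in\La_y\cap D_L .
\end{equation}
Then its Poisson transform satisfies $|\nabla u(o)|\le C(e^{-r}+p(y))$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Take $S$ to be a large constant multiple of $nJ/\eta$. Given a Borel function $f:\La\bs X\to[0,1]$, let $\phi$ and $u$ be as in Lemma \ref{lem:folner}. For $0\le\tau\le1$, the function $\phi\circ\exp(\tau Z)$ satisfies \eqref{eq:almost} at the frame $y\exp\tau Z$. Therefore
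$$|\nabla u(\exp(\tau Z)o)|\le C\big(e^{-r}+p(y\exp\tau Z)\big).$$
Integrate over $\tau$ and use the second assertion of Lemma \ref{lem:folner}. Then take the supremum over $f$. This suffices because both measures are right $K$-invariant.
\end{proof}

The rest of the section proves Proposition \ref{prop:gradient}. Fix $\alpha\in\Pi$, and write $a=s^n$. All constants can be chosen the same for the finitely many $\alpha$.

\subsection{The martingale}
Let $m$ be the law of the convergent product
$$(av_1a^{-1})(a^2v_2a^{-2})(a^3v_3a^{-3})\cdots .$$
It is supported in $U_{Ce^{-n}}$. Define $\Psi$ by \eqref{eq:Psi}. Since $a$ fixes $\F_\alpha$ pointwise, we have $av_1v\zeta=(av_1a^{-1})(ava^{-1})\zeta$, and so $\E\,\Psi(gav_1)=\Psi(g)$. Thus $\psi_j=\Psi(g_j)$ is a martingale in the unit ball of $L^2(\F_\alpha)$. Its increments are orthogonal, so
\begin{equation}\label{eq:energy}
\sum_{j\ge2}\E\,\Delta_j\le2,\qquad\text{where}\quad\Delta_j=\E\big[\norm{\psi_j-\psi_{j-2}}_2^2\ \big|\ g_0,\dots,g_{j-2}\big].
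\end{equation}

We have $g_j=g_{j-2}\,a\,w\,a$, where $w=v_{j-1}(av_ja^{-1})$ is independent of $g_0,\dots,g_{j-2}$. The density of $w$ equals $1/\vol(U_1)$ at every point $w_0$ with $w_0\,aU_1a^{-1}\subset U_1$. Let $R\ge1$, and suppose that
\begin{equation}\label{eq:interior}
v_{j-1}\,a\,U_1U_RU_1\,a^{-1}\subset U_1 .
\end{equation}
Then the density has this value on all of $w\,aU_Ra^{-1}$. Since $g_jv=g_{j-2}\,a\,w(ava^{-1})\,a$, a change of variables gives
\begin{equation}\label{eq:local}
\int_{U_R}\norm{\Psi(g_jv)-\psi_{j-2}}_2^2\,dv\le e^{Cn}\Delta_j .
\end{equation}
Condition \eqref{eq:interior} can fail only if $v_{j-1}$ is within $CR^Ce^{-n}$ of the boundary of $U_1$. This has probability at most $CR^Ce^{-n}$.

\subsection{Choice of the parameters}
We make each of the three terms in Lemma \ref{lem:compare} at most $\eta/3$, in turn.
\begin{itemize}
\item Choose $R=e^{C_2r}$ to control the first term.
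\item Choose $n=\lceil C_3r\rceil\ge r$ to control the second, with $\tau=Ce^{-n}$. Take $C_3$ so large that \eqref{eq:interior} also fails with probability at most $e^{-2r}$.
\item Choose $C_4$ so that \eqref{eq:local} controls the third whenever $\Delta_j\le e^{-C_4r}$.
\end{itemize}
Finally put $J=\lceil e^{(C_4+2)r}\rceil$.

Call $j\in\{1,\dots,J\}$ \emph{regular} if $j\ge2$, \eqref{eq:interior} holds and $\Delta_j\le e^{-C_4r}$. For regular $j$, Lemma \ref{lem:compare} gives
\begin{equation}\label{eq:close}
|u(g_jx)-u_{\psi_{j-2}}(x)|\le\eta\qquad\text{whenever } d(o,x)\le r+1 .
\end{equation}
By \eqref{eq:energy}, the expected number of irregular $j$ is at most $1+2e^{C_4r}+e^{-2r}J\le4e^{-2r}J$. So with probability at least $1-4e^{-r}$ there are fewer than $e^{-r}J$ of them. Consequently, with probability at least $1-4e^{-r}-p_\alpha(y)$, there is a regular $j$ for which $yg_j$ is $(\alpha,r)$-transverse.

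\subsection{Stopping at a short loop}
Take such a $j$, and take $\ga\in\La_{yg_j}$ with $|\ga|\le r$ and $\dist(\ga,Q)\ge e^{-r}$. Then $g_j\ga g_j^{-1}\in\La_y\cap D_L$, so \eqref{eq:almost} gives $|u(g_j\ga x)-u(g_jx)|\le\eta$ for all $x$. With \eqref{eq:close}, this yields
$$|u_{\psi_{j-2}}(\ga x)-u_{\psi_{j-2}}(x)|\le3\eta\qquad\text{for } d(o,x)\le1 .$$
By Lemma \ref{lem:flat} and \eqref{eq:ell}, we get $|\ell(\psi_{j-2})|\le Ce^{-2r}\le e^{-r}$.

The sequence $\ell(\psi_i)$ is a bounded martingale. Stop it at the first time its norm is at most $e^{-r}$, or at time $J$ if that comes first. Optional stopping gives
\begin{equation}\label{eq:stop}
\int_K|\ell(\Psi(k_0))|\,dk_0=\E|\ell(\psi_0)|\le C\big(e^{-r}+p_\alpha(y)\big).
\end{equation}

It remains to relate this to $\nabla u(o)$. By definition,
$$\int_Kk_0\,\ell(\Psi(k_0))\,dk_0=\int_U\int_{K_\alpha}\int_K\phi(k_0vkB)\,k_0kH_\alpha\,dk_0\,dk\,dm(v).$$
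For $v$ in the support of $m$, we can write $vkB=k_1B$ with $k_1\in K$ and $\norm{k_1-k}\le Ce^{-n}$. After the substitution $k'=k_0k_1$, the inner integral becomes $\int_K\phi(k'B)\,k'H_\alpha\,dk'+O(e^{-n})$. So \eqref{eq:stop} gives
$$\Big|\int_K\phi(kB)\,kH_\alpha\,dk\Big|\le C\big(e^{-r}+p_\alpha(y)\big).$$
The vector $H_\rho$ is a linear combination of the $H_\alpha$ with $\alpha\in\Pi$. Proposition \ref{prop:gradient} now follows from \eqref{eq:grad}. \qed

\section{Applications and Related Results}\label{sec:apps}

\subsection{Subgroups of infinite index}
Theorem \ref{thm:main} gives the following quantitative strengthening of the normal subgroup theorem of Margulis for cocompact lattices in $G$.

\begin{corollary}
Let $\Gamma<G$ be a cocompact lattice with a word metric. There are $c',C'>0$ such that, for every subgroup $\La<\Gamma$ of infinite index and every $R\ge C'$, there is $g\in\Gamma$ of length at most $R$ for which $g^{-1}\La g$ has no nontrivial element of length at most $c'\log R$.
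\end{corollary}

\begin{proof}
Choose a point of $X$ with trivial stabilizer in $\Gamma$. Its injectivity radius in $\La\bs X$ is bounded below independently of $\La$. Apply Theorem \ref{thm:main} there, and use the fact that the orbit map $\Gamma\to X$ is a quasi-isometry.
\end{proof}

\subsection{The thin part of a space of finite volume}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
Put $r_1=c_1\log\log V$ and $r=C_0r_1$, and take $n,J,S$ from Proposition \ref{prop:key}. Choose $c_1$ so small that $S\le\sqrt{\log V}$. Let
$$Y_t=\{y:\iota(y)\le t\},\qquad \beta(t)=\vol(Y_t)/V.$$
We first show that
\begin{equation}\label{eq:psmall}
\int_{Y_{r_1}}p(y)\,dy\le Ce^{-cr_1}V .
\end{equation}

By \eqref{eq:GLM} and the invariance of Haar measure, for every $A>0$ and $t\ge0$,
$$\int_Y\min(W,A)\le\int_Y\min(2^{-t}W+C,A).$$
Letting $t\to\infty$ and then $A\to\infty$ gives $\int_YW\le CV$. So the set where $\varrho<e^{-r_1}$ has volume at most $Ce^{-\delta r_1}V$. By Lemma \ref{lem:transverse}(1), the frames of $Y_{r_1}$ which are not $(\alpha,r)$-transverse have volume at most $Ce^{-cr_1}V$.

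Now choose $y$ uniformly in $Y$. The sequence $(yg_j)_{j\ge0}$ is stationary. Let $E_i$ be the event that $yg_i$ is $(\alpha,r)$-transverse but fewer than $e^{-r}J$ of the next $J$ frames are. At most $e^{-r}J+1$ of the events $E_0,\dots,E_{J-1}$ can occur together, as one sees by considering the first that occurs. Hence $E_0$ has probability at most $e^{-r}+1/J\le2e^{-r}$. Since $Y_{r_1}$ is $K$-invariant, \eqref{eq:psmall} follows.

Let $f_y$ be the density of $\delta_y*\sigma_S$. For $t\le r_1-2$ and $z\in Y$, put
$$F_z(y)=1_{Y_t}(y)\sqrt{f_y(z)} .$$
This function is supported in $zD_{CS}$, whose volume is at most $V/2$ when $V$ is large. So at least half of $\norm{F_z}_2^2$ is carried by the orthogonal complement of the constants. The spectral gap gives
$$\kappa\norm{F_z}_2^2\le\iint|F_z(yh)-F_z(y)|^2\,db(h)\,dy .$$

Integrate this over $z$. The left side becomes $\kappa\beta(t)V$. On the right, a pair $(y,h)$ with exactly one of $y$ and $yh$ in $Y_t$ contributes $1$, and has $y\in Y_{t+2}\setminus Y_{t-2}$. A pair with both in $Y_t$ contributes
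$$\int\big|\sqrt{f_{yh}}-\sqrt{f_y}\big|^2\,dz\le\norm{\delta_{yh}*\sigma_S-\delta_y*\sigma_S}.$$
By Proposition \ref{prop:key} and \eqref{eq:psmall}, these last terms have total at most $Ce^{-cr_1}V$. Thus
$$\kappa\beta(t)\le\beta(t+2)-\beta(t-2)+Ce^{-cr_1}.$$
Since $\beta$ is nondecreasing,
$$(1+\kappa)\,\beta(t-2)\le\beta(t+2)+Ce^{-cr_1}\qquad(t\le r_1-2).$$
Iterating $\lfloor r_1/8\rfloor$ times, starting from $\beta(r_1)\le1$, gives $\beta(r_1/2)\le Ce^{-cr_1}$. As $r_1=c_1\log\log V$ and $\iota=2\inj$, the theorem follows after decreasing $c$.
\end{proof}

The last application bounds fixed point ratios in finite actions, whether or not the lattice has the congruence subgroup property.

\begin{corollary}
Let $\Gamma<G$ be a lattice. There is $C'=C'(\Gamma)$ such that in every transitive action of $\Gamma$ on $d\ge C'$ points, each $\ga\in\Gamma\setminus\{e\}$ with $|\ga|\le c\log\log d$ fixes at most $C'd/(\log d)^{c}$ points.
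\end{corollary}

\begin{proof}
Write the set as $\La\bs\Gamma$, and fix a neighborhood $O\subset D_1$ of $e$ which injects into $\Gamma\bs G$. The sets $\La gO\subset\La\bs G$, for $\La g\in\La\bs\Gamma$, are disjoint and have volume $\vol(O)$. If $\ga$ fixes $\La g$, then $\iota\le|\ga|+2$ on $\La gO$. Now apply Theorem \ref{thm:lattice} to $\La$, whose covolume is $d\vol(\Gamma\bs X)$.
\end{proof}

\end{document}
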